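# Annealed Sampling for the Ising Model: Every Temperature in Subcubic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that estimates the partition function of the ferromagnetic Ising model on any $n$-vertex graph, to relative error $\varepsilon$, in $\widetilde O(n^2/\varepsilon^2)$ operations. The bound is uniform in the temperature and the bond strengths, and one computation serves every external field, including zero. The best earlier bound known to us that holds at every temperature is $\widetilde O(n^3/\varepsilon^2)$. For equal bond strengths, we also compute a table that determines the partition function at all temperatures simultaneously. It costs $\widetilde O((n/\varepsilon)^{5/2})$ operations in zero field and $\widetilde O((n/\varepsilon)^{11/4})$ for all fields together. The proof routes a flow among the subgraphs of the high-temperature expansion and needs no mixing-time bound.

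## I. Introduction

The partition function $Z$ of the ferromagnetic Ising model determines its thermodynamics, and computing $Z$ exactly is #P-hard. Jerrum and Sinclair [1] showed that it can be approximated in polynomial time, though with a polynomial of high degree. Streib, Streib, Beichl, and Sullivan [2] proposed a faster heuristic, $\mathcal A_{\rm cycle}$, based on Chen's stratified sampling [3]. On a graph with $m$ edges, a run takes $O(m^3)$ operations and gives unbiased estimates of coefficients that serve all temperatures. They left its variance, and hence the number of runs required, as an open problem. The same zero-field coefficients were recently estimated by Wang–Landau sampling, with numerical validation [4].

The rigorous approach is to call a sampler repeatedly. Feng, Guo, and Zhang [5] recently found a zero-field sampler that takes $\widetilde O(n^2)$ time at any fixed temperature. The standard reductions [6, 7] use $\widetilde O(n/\varepsilon^2)$ samples. On lattices the combination therefore costs $\widetilde O(n^3/\varepsilon^2)$, for one temperature or for an interval of them. Faster methods exist in restricted regimes, such as a field bounded away from zero or a temperature in the tree-uniqueness range [8–10]. We know of no better bound that holds at every temperature.

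In this paper, we prove the following bounds for every graph. Each output is within $\varepsilon$ of $\ln Z$ over its whole range, with probability at least $1-\delta$. The notation $\widetilde O$ hides powers of $\log(n/(\varepsilon\delta))$ and nothing else.

| Range covered by one output | Operations |
|---|---|
| one temperature, all fields (Theorem 1) | $\widetilde O(n^2/\varepsilon^2)$ |
| all temperatures, zero field (Theorem 2) | $\widetilde O((n/\varepsilon)^{5/2})$ |
| all temperatures, all fields (Theorem 2) | $\widetilde O((n/\varepsilon)^{11/4})$ |

The first line saves a factor of $n$, so that estimating $Z$ costs about as much as one sample from [5]. The second improves on $n^3/\varepsilon^2$ when $\varepsilon\gg1/n$. For fixed $\varepsilon$ and connected graphs, all three are asymptotically below the $m^3$ bound for a single run of $\mathcal A_{\rm cycle}$. We also show that $\mathcal A_{\rm cycle}$ can require exponentially many runs.

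Our algorithm starts at infinite field and lowers the field gradually, as in [1]. It moves odd-degree vertices in the manner of the worm algorithm [11], and it uses the estimator of Jarzynski and Neal [12, 13]. Analyzing such a process through the energy of a flow is due to Guo, Tao, and Chen [14] for diffusions, and was developed for discrete sampling by He et al. [15]. Exchanging paths between two subgraphs goes back to [1]. Related exchanges appear in the transport flows of [16] and in the edge-count inequality of [5]. The idea of first merging well-connected vertices is also from [5].

The main new ingredient is Lemma 2. For a suitable choice of rates, it shows that a change of field is carried by a flow of energy $O(n)$, uniformly as the field tends to zero. With the same rates, the work per unit time is at most a constant times the total edge weight.

## II. Definitions and Terminology

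This section fixes notation and records two elementary facts.

### A. Ising Model

Let $G=(V,E)$ be a simple graph with $n\ge2$ vertices and $m\ge1$ edges. The energy of $\sigma\in\{\pm1\}^V$ is
$$H(\sigma)=-\sum_{uv\in E}J_{uv}\sigma_u\sigma_v-B\sum_{v}\sigma_v ,$$
with all $J_{uv}>0$, and $Z=\sum_\sigma\exp(-\beta H(\sigma))$. Since $Z$ is even in $B$, we take $B\ge0$. Put
$$\lambda_e=\tanh(\beta J_e),\qquad \mu=\tanh(\beta B),\qquad \Lambda=\sum_e\lambda_e .$$

We identify a spanning subgraph with its edge set $X\subseteq E$. Let $K(X)$ be its number of odd-degree vertices, and let $w(X)=\prod_{e\in X}\lambda_e$. The high-temperature expansion concerns
$$Z'(\mu)=\sum_{X\subseteq E}w(X)\mu^{K(X)},\qquad \pi_\mu(X)=\frac{w(X)\mu^{K(X)}}{Z'(\mu)} .$$
When $J_e=1$, this is the polynomial $\sum x_{k,e}\lambda^e\mu^{2k}$ of [2].

We work with $\zeta(\mu)=Z'(\mu)/Z'(1)$. Let $\mathbb E_\sigma$ average over independent spins of mean $\mu$, and let $C(\sigma)$ be the sum of $J_e$ over the edges whose ends disagree. Expanding the product below gives
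$$\zeta=\mathbb E_\sigma\prod_{uv\in E}\frac{1+\lambda_{uv}\sigma_u\sigma_v}{1+\lambda_{uv}}=\mathbb E_\sigma\exp(-2\beta C(\sigma)).\tag{1}$$
Consequently
$$Z=(2\cosh\beta B)^n\exp\Big(\beta\sum_eJ_e\Big)\,\zeta ,$$
and it suffices to estimate $\ln\zeta$. The all-plus configuration shows that $2^{-n}\le\zeta\le1$. We also allow $\lambda_e=1$, which in the product form of (1) forces the ends of $e$ to agree.

For $e=uv$, let $K_e(X)$ count the odd vertices of $X$ other than $u$ and $v$.

**Lemma 1.** *For $e=uv$ and $a,b\in\{0,1\}$, let $N_{ab}$ be the sum of $w(X)\mu^{K_e(X)}$ over all $X\not\ni e$ in which the degrees of $u$ and $v$ have parities $a$ and $b$. Then $N_{ab}\le Z'(\mu)$.*

*Proof.* Take independent spins with mean $0$ at $u,v$ and mean $\mu$ elsewhere. Then
$$N_{ab}=\mathbb E\Big[\sigma_u^a\sigma_v^b\prod_{xy\in E\setminus\{e\}}(1+\lambda_{xy}\sigma_x\sigma_y)\Big].$$
The product is nonnegative, so $N_{ab}\le N_{00}$. Every term of $N_{00}$ is a term of $Z'(\mu)$. ∎

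### B. Pairing Paths

Write $\oplus$ for symmetric difference. Two subgraphs that differ in one edge form a *link*.

Every $D\subseteq E$ contains edge-disjoint paths, of total length at most $n-1$, whose ends are the odd vertices of $D$, each occurring once. To find them, delete cycles from $D$ until a forest remains. This changes no parity. Then repeatedly remove a path joining two leaves of the same component.

For each $D$ we fix one such family $\mathcal P(D)$ and a direction for each of its paths. These paths are used only in the analysis.

## III. Algorithms

We first describe one annealing run. We then combine runs into $\mathcal A_{\rm field}$, which treats one temperature, and $\mathcal A_{\rm temp}$, which treats all of them.

### A. Annealed Sampling

For $0<\mu\le1$, define
$$a_e(X)=\begin{cases}1&e\in X,\\ \lambda_e&e\notin X,\end{cases}\qquad r_v(X)=\begin{cases}1/\mu&v\text{ odd in }X,\\ \mu&v\text{ even in }X.\end{cases}$$
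The edge $e=uv$ is flipped at rate
$$q_\mu(X,X\oplus e)=a_e(X)\big(r_u(X)+r_v(X)\big).$$
For the link $\ell=\{X,X\oplus e\}$, checking the possible parities gives
$$c(\ell):=\pi_\mu(X)\,q_\mu(X,X\oplus e)=\frac{w(X\cup e)\,\mu^{K_e(X)}\,\gamma(\ell)}{Z'(\mu)}.\tag{2}$$
Here $\gamma(\ell)=2\mu$ if $u$ and $v$ have equal parities in $X$, and $\gamma(\ell)=1+\mu^2$ otherwise. The right side is unchanged when $X$ is replaced by $X\oplus e$, so the rates are reversible for $\pi_\mu$. By Lemma 1,
$$\sum_\ell c(\ell)\le\sum_e\lambda_e\big(4\mu+2(1+\mu^2)\big)\le8\Lambda.\tag{3}$$

> **Algorithm 1** (one run, with speed $\tau$ and duration $S$)
>
> 1. Put each edge $e$ into $X_0$ independently with probability $\lambda_e/(1+\lambda_e)$.
> 2. For $0\le s\le S$, evolve $X_s$ in continuous time with rates $\tau q_\mu$, where $\mu=\mathrm e^{-s}$.
> 3. Report $\hat\zeta_s=\exp\big(-\int_0^sK(X_t)\,dt\big)$ as the estimate of $\zeta(\mathrm e^{-s})$.

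Step 1 samples exactly from $\pi_\mu$ at $\mu=1$.

### B. Field Algorithm

Given $0<\eta\le1/3$, set
$$S=\ln\frac n{\sqrt\eta},\qquad \tau=\frac{2^{15}nS}{\eta^2},\qquad L=\Big\lceil\log_2\frac{32n^2}\eta\Big\rceil,$$
$$\Lambda_0=33L^2n,\qquad N_0=16S(16\tau\Lambda_0+2n).$$
Let $M=\lceil S\sqrt{n/\eta}\,\rceil$, and let $s_i=iS/M$ for $0\le i\le M$.

On a dense graph $\Lambda$ may be large, so we first *thin* $G$. Draw independent subgraphs $\Gamma_1,\dots,\Gamma_L$, each containing every edge $e$ independently with probability $\lambda_e/L$. Put two vertices in the same *class* if they are connected in every $\Gamma_i$. Form $G^*$ by replacing the edges inside each class with a spanning star of edges of weight $\lambda=1$. Edges between classes keep their weights.

> **Algorithm 2:** $\mathcal A_{\rm field}(\beta,\eta,\delta)$
>
> 1. Let $N$ be the least odd integer with $N\ge18\ln((M+1)/\delta)$.
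> 2. Repeat independently $N$ times: thin $G$, and run Algorithm 1 on $G^*$, allowing at most $N_0$ flips.
> 3. For each $i$, output the median $y_i$ of the $N$ values of $\ln\hat\zeta_{s_i}$.

A run that exhausts its flips keeps its last state. To estimate $\ln\zeta(\mu)$ at an arbitrary $\mu$, interpolate the $y_i$ linearly in $s=-\ln\mu$. For $\mu\le\mathrm e^{-S}$, use $y_M$.

### C. Temperature Algorithm

Here we take $J_e=1$, as in [2]. The function $\ln\zeta$ is convex in $\beta$ at fixed $\mu$, so we bisect until chords approximate it well (compare [6, 17]). All fields share a single bisection.

Let $I\subseteq\{0,\dots,M\}$ index the fields of interest, and set
$$\beta_{\max}=\frac{n+\ln(1/\eta)}2,\qquad p=\Big\lceil\sqrt{|I|n/\eta}\,\Big\rceil,$$
$$d=\Big\lceil\log_2\frac{m\beta_{\max}}\eta\Big\rceil,\qquad N_1=4pd+3 .$$
Write $y_i(\beta)$ for the output of $\mathcal A_{\rm field}(\beta,\eta,\delta/N_1)$, computed once for each $\beta$ that is needed. We set $y_i(0)=0$.

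> **Algorithm 3:** $\mathcal A_{\rm temp}(I,\eta,\delta)$
>
> 1. Start with the interval $[0,\beta_{\max}]$.
> 2. To process $[a,b]$, test whether $\frac12\big(y_i(a)+y_i(b)\big)-y_i\big(\frac{a+b}2\big)>6\eta$ for some $i\in I$. If so, process both halves. Otherwise, retain $[a,b]$.
> 3. Output the $y_i$, for $i\in I$, at the ends of the retained intervals. Abort if more than $N_1$ temperatures are requested.

To evaluate the table, interpolate linearly in $\beta$, using the values at $\beta_{\max}$ for larger $\beta$. Then interpolate in the field as before. To cover all fields we take $I=\{0,\dots,M\}$.

### D. No external field

When $B=0$, only $y_M$ is needed, and we take $I=\{M\}$. The runs still pass through subgraphs with odd vertices, but fewer temperatures are required.

## IV. Performance

### A. Convergence

We begin with the flow. A *flow* is a function $j(X,X')=-j(X',X)$ supported on links.

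**Lemma 2.** *For all weights $\lambda_e\in(0,1]$ and all $\mu\in(0,1]$, there is a flow $j$, continuous in $\mu$, with*
$$\sum_{X'}j(X,X')=\pi_\mu(X)\big(K(X)-\mathbb E_{\pi_\mu}K\big),\tag{4}$$
$$\sum_\ell|j(\ell)|\le2n,\qquad \sum_\ell\frac{j(\ell)^2}{c(\ell)}\le32n.\tag{5}$$
*Moreover, $\operatorname{Var}_{\pi_\mu}K\le2n$.*

*Proof.* Write $\pi=\pi_\mu$. Each end of a path $P\in\mathcal P(X\oplus Y)$ is odd in exactly one of $X$ and $Y$. Call $(X,Y,P)$ *active* if both ends are odd in $X$. For each active triple, send $2\pi(X)\pi(Y)$ units from $X$ to $X\oplus P$ by flipping the edges of $P$ in order. Let $j$ be the net flow.

*Net outflow.* The map $(X,Y)\mapsto(X\oplus P,Y\oplus P)$ preserves $X\oplus Y$. It exchanges the edges of $P$, and the parities of its ends, between the two subgraphs. It therefore preserves $\pi(X)\pi(Y)$.

Under this map, the routes that end at $X$ correspond to the triples $(X,Y,P)$ with both ends odd in $Y$. Let $n_X$ and $n_Y$ count the paths of $\mathcal P(X\oplus Y)$ with both ends odd in $X$ and in $Y$, respectively. The net outflow at $X$ is then
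$$2\pi(X)\sum_Y\pi(Y)(n_X-n_Y).$$
Since $2(n_X-n_Y)=K(X)-K(Y)$, this proves (4).

Now multiply (4) by $K(X)$ and sum over $X$. Each route lowers $K$ by $2$ from start to finish, so $\operatorname{Var}K=4\,\mathbb E\,n_X\le2n$.

*Traffic.* Let $\theta(\ell)\ge|j(\ell)|$ be the total amount sent across $\ell$ in either direction. The paths of $\mathcal P(X\oplus Y)$ have total length less than $n$, so $\sum_\ell\theta(\ell)\le2n$. Both bounds in (5) will follow once we show that
$$\theta(\ell)\le16\,c(\ell).\tag{6}$$

Fix a link $\ell=\{U^-,U^+\}$ with $U^+=U^-\cup e$, and an active triple whose route crosses it. Suppose $P$ starts at $x$ and traverses $e$ from $u$ to $v$. Let $P'$ be the part of $P$ before $e$, and put
$$U=X\oplus P',\qquad W=Y\oplus P',\qquad W^-=W\setminus e .$$
Then $U\in\ell$, and $e$ lies in exactly one of $U$ and $W$.

The pair $(U,W^-)$ determines the triple. Indeed, it determines $W$, hence $U\oplus W=X\oplus Y$, hence the directed path of $\mathcal P(X\oplus Y)$ through $e$, and hence $P'$.

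We have $w(X)w(Y)=w(U^+)w(W^-)$. Outside $\{u,v\}$, the path $P'$ can change a parity only at $x$, and there it exchanges the parities of $X$ and $Y$. Therefore
$$\pi(X)\pi(Y)=\frac{w(U^+)\mu^{K_e(U^-)}}{Z'}\cdot\frac{w(W^-)\mu^{K_e(W^-)}}{Z'}\cdot\mu^g,$$
where $g$ is the number of $u,v$ that are odd in $X$ plus the number that are odd in $Y$.

We claim that $\mu^g\le\gamma(\ell)$. If $g\ge1$, this holds because $\gamma(\ell)\ge\mu$. If $g=0$, then $u$ and $v$ are even in $X$, so $u\ne x$. Flipping $P'$ then makes $u$ odd and leaves $v$ even. Thus $\gamma(\ell)=1+\mu^2\ge1$, as claimed.

By (2), the triple sends at most
$$2c(\ell)\,w(W^-)\mu^{K_e(W^-)}/Z'$$
across $\ell$. There are two choices of $U$. By Lemma 1, the sum of $w(W^-)\mu^{K_e(W^-)}/Z'$ over all $W^-$ is at most $4$. This proves (6). ∎

The next lemma converts the flow into an error bound, following the strategy of [14, 15].

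**Lemma 3.** *For $0\le s\le S$, Algorithm 1 satisfies*
$$\mathbb E\,\hat\zeta_s=\zeta(\mathrm e^{-s}),\qquad \mathbb E\left|\frac{\hat\zeta_s}{\zeta(\mathrm e^{-s})}-1\right|\le\sqrt{\frac{128\,nS}\tau}.$$
*The probability that it makes more than $N_0$ flips is at most*
$$\frac{S(16\tau\Lambda+2n)}{N_0}+\sqrt{\frac{8nS}\tau}.$$

*Proof.* Use a subscript $s$ for quantities at $\mu=\mathrm e^{-s}$. Let $\mathcal L_s$ be the generator with rates $\tau q_s$, and let $\mathbb P$ be the law of the trajectory.

*Unbiasedness.* The vector $\rho_s(X)=\mathbb E[\hat\zeta_s\mathbf 1(X_s=X)]$ solves the linear equation
$$\partial_s\rho_s=\rho_s\mathcal L_s-K\rho_s .$$
By reversibility, so does $w(X)\mathrm e^{-sK(X)}/Z'(1)$, and the two agree at $s=0$. They therefore agree for all $s$. Summing over $X$ gives $\mathbb E\hat\zeta_s=\zeta(\mathrm e^{-s})$.

*A comparison process.* Let $\mathbb Q$ be the law of the process with the same initial distribution and with rates
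$$\tau q_s(X,X')+\frac{\max(j_s(X,X'),0)}{\pi_s(X)} .$$
We have $\partial_s\pi_s=-\pi_s\,(K-\mathbb E_{\pi_s}K)$. By (4), $\pi_s$ solves the forward equation of this process. Hence under $\mathbb Q$, the subgraph $X_s$ has law exactly $\pi_s$ at every time.

For two jump processes with the same initial law and rates $\alpha'$ and $\alpha$, the log-likelihood ratio of a trajectory is the sum of $\ln(\alpha'/\alpha)$ over its jumps, minus the time integral of the difference of the total rates. Taking its expectation under $\mathbb Q$ gives the relative entropy
$$\mathrm{KL}(\mathbb Q\|\mathbb P)=\int_0^S\sum_\ell\tau c_s(\ell)\,\psi\!\left(\frac{|j_s(\ell)|}{\tau c_s(\ell)}\right)ds,$$
where $\psi(y)=(1+y)\ln(1+y)-y$. Since $\psi(y)\le y^2/2$ for $y\ge0$, the bound (5) yields
$$\mathrm{KL}(\mathbb Q\|\mathbb P)\le\kappa:=16nS/\tau .$$

*Error.* Let $R=\hat\zeta_s/\zeta(\mathrm e^{-s})$. By unbiasedness, $d\widetilde{\mathbb P}=R\,d\mathbb P$ defines a probability measure. Since $\partial_t\ln\zeta(\mathrm e^{-t})=-\mathbb E_{\pi_t}K$,
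$$\ln R=-\int_0^s\big(K(X_t)-\mathbb E_{\pi_t}K\big)\,dt .$$
This has mean zero under $\mathbb Q$. Hence
$$\mathrm{KL}(\mathbb Q\|\widetilde{\mathbb P})=\mathrm{KL}(\mathbb Q\|\mathbb P)-\mathbb E_{\mathbb Q}\ln R\le\kappa .$$
Pinsker's inequality states that $\|\mathbb Q-\mathbb P\|_1\le\sqrt{2\,\mathrm{KL}(\mathbb Q\|\mathbb P)}$. Applying it twice,
$$\mathbb E_{\mathbb P}|R-1|=\|\widetilde{\mathbb P}-\mathbb P\|_1\le2\sqrt{2\kappa}=\sqrt{128nS/\tau}.$$

*Flips.* By (3) and (5), the expected number of flips under $\mathbb Q$ is
$$\int_0^S\sum_\ell\big(2\tau c_s(\ell)+|j_s(\ell)|\big)\,ds\le S(16\tau\Lambda+2n).$$
Apply Markov's inequality under $\mathbb Q$. By Pinsker's inequality, passing to $\mathbb P$ changes the probability of an event by at most $\sqrt{\kappa/2}$. ∎

We turn to thinning. The reduction in [5] is for a constant temperature in zero field. The version below has no such restriction.

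**Lemma 4.** *With probability at least $15/16$, the graph $G^*$ has total weight at most $\Lambda_0$, and its function $\zeta^*$ satisfies $|\ln\zeta^*(\mu)-\ln\zeta(\mu)|\le\eta$ for every $\mu\in[0,1]$.*

*Proof.* Let $\Gamma$ be distributed as $\Gamma_1$.

*Weight.* We argue as in the sampling lemma of [18]. For $e=uv$,
$$\frac{\lambda_e}L\Pr(u,v\text{ are not connected in }\Gamma)\le\Pr(e\text{ is a bridge of }\Gamma).$$
A graph has fewer than $n$ bridges. An edge between classes has its ends separated in some $\Gamma_i$, so the expected total weight of such edges is at most $L^2n$. It exceeds $32L^2n$ with probability at most $1/32$. The stars add weight less than $n$.

*Accuracy.* Call a pair of vertices *weak* if $\Gamma$ connects it with probability less than $1/2$. The probability that some class contains a weak pair is at most $n^22^{-L}\le1/32$. Suppose that none does. By (1), $\zeta^*/\zeta$ is the Gibbs probability in $G$ that the spins are constant on every class.

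We bound this probability with the Edwards–Sokal coupling [19]. Write each factor in (1) as
$$1-p_e+p_e\mathbf 1(\sigma_u=\sigma_v),\qquad p_e=\frac{2\lambda_e}{1+\lambda_e}.$$
Expanding the product couples the Gibbs distribution to a random edge set $F$, with the spins constant on each component of $F$. The weight of $F$ is
$$\prod_{e\in F}p_e\prod_{e\notin F}(1-p_e)\prod_{A}\left[\Big(\frac{1+\mu}2\Big)^{|A|}+\Big(\frac{1-\mu}2\Big)^{|A|}\right],$$
where $A$ runs over the components of $F$.

Merging two components multiplies the last product by at least $1/2$. This is because $2(aa'+bb')\ge(a+b)(a'+b')$ whenever $a\ge b$ and $a'\ge b'$. So, whatever the states of the other edges, $e$ belongs to $F$ with probability at least $p_e/(2-p_e)=\lambda_e$.

The union of $L$ independent copies of $\Gamma$ contains each edge independently with probability at most $\lambda_e$. Exposing edges one at a time, we can therefore couple $F$ to contain such a union. A pair that is not weak is then separated in $F$ with probability at most $2^{-L}$.

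A union bound over the edges of the stars gives
$$1\ge\zeta^*/\zeta\ge1-n2^{-L}\ge1-\eta/2 .$$
This implies the stated accuracy. ∎

**Lemma 5.** *If $|y_i-\ln\zeta(\mathrm e^{-s_i})|\le\xi$ for all $i$, then the interpolant of Section III B is within $\xi+\eta/2$ of $\ln\zeta(\mu)$ for all $\mu\in[0,1]$. For $\mu\le\mathrm e^{-S}$, only the hypothesis for $i=M$ is needed.*

*Proof.* The second derivative of $\ln\zeta(\mathrm e^{-s})$ is $\operatorname{Var}K$, which lies in $[0,2n]$ by Lemma 2. The error of linear interpolation on $[0,S]$ is thus at most $2n(S/M)^2/8\le\eta/4$.

For smaller $\mu$, let $\langle\cdot\rangle_0$ denote the zero-field Gibbs average. Odd correlations vanish in zero field, so (1) gives
$$\frac{\zeta(\mu)}{\zeta(0)}=\Big\langle\prod_v(1+\mu\sigma_v)\Big\rangle_0\le\sum_k\binom n{2k}\mu^{2k}\le\cosh(n\mu)\le\mathrm e^{n^2\mu^2/2}.$$
Since $\zeta$ is nondecreasing in $\mu$, its logarithm varies by at most $\eta/2$ on $[0,\mathrm e^{-S}]$. ∎

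### B. Running time

We count arithmetic operations on real numbers, evaluations of elementary functions, and uniform random draws. Section IV C shows that a flip costs $O(\log n)$ operations. Throughout, $0<\varepsilon,\delta<1$.

**Theorem 1.** *Let $G$ have arbitrary positive bond strengths, and let $\beta>0$. With probability at least $1-\delta$, the output of $\mathcal A_{\rm field}(\beta,\varepsilon/3,\delta)$ determines $\ln Z$ to within $\varepsilon$ for every field $B$ simultaneously. The number of operations is*
$$O\!\left(\frac{n^2}{\varepsilon^2}\,\log^5\frac n\varepsilon\;\log\frac n{\varepsilon\delta}\right).$$

*Proof.* Fix $i$ and one repetition. Thinning fails with probability at most $1/16$. Suppose it succeeds, and apply Lemma 3 to $G^*$.

With our choice of $\tau$, we have $\mathbb E|R-1|\le\eta/16$. So $|R-1|>\eta/2$ with probability at most $1/8$, and otherwise $|\ln R|\le\eta$. The limit on flips is exceeded with probability at most $1/16+\eta/64<1/8$.

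The recorded value is therefore within $2\eta$ of $\ln\zeta(\mathrm e^{-s_i})$ with probability at least $11/16>2/3$. By Hoeffding's inequality [20], the median fails with probability at most $\mathrm e^{-N/18}$. Hence, with probability at least $1-\delta$,
$$|y_i-\ln\zeta(\mathrm e^{-s_i})|\le2\eta\quad\text{for all }i.\tag{7}$$
Lemma 5 now gives an error of at most $3\eta=\varepsilon$.

Each repetition spends $O(L(n+m))$ operations on thinning and initialization, where $m\le n^2$. It then makes at most $N_0=O(n^2S^2L^2/\eta^2)$ flips. Multiplying by the cost of a flip and by $N$ gives the bound. ∎

Theorem 1 also covers nonuniform fields $B_v\ge0$. Join a new vertex to each $v$ with $B_v>0$ by a bond of strength $B_v$. The zero-field partition function of the enlarged graph is $2Z$.

**Theorem 2.** *Let $J_e=1$ and $\eta=\varepsilon/23$. Each of the following holds with probability at least $1-\delta$.*

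1. *With $I=\{M\}$, the output of $\mathcal A_{\rm temp}$ determines $\ln Z$ to within $\varepsilon$ at $B=0$ for all $\beta\ge0$. The algorithm uses $\widetilde O((n/\varepsilon)^{5/2})$ operations.*
2. *With $I=\{0,\dots,M\}$, it does so for all $\beta\ge0$ and all $B$. The algorithm uses $\widetilde O((n/\varepsilon)^{11/4})$ operations.*

*Proof.* Let $F_i(\beta)$ be $\ln\zeta$ at inverse temperature $\beta$ and $\mu=\mathrm e^{-s_i}$. By (1), $F_i$ is convex and nonincreasing, takes values in $[-n,0]$, and has slope at least $-2m$.

Each call to $\mathcal A_{\rm field}$ uses fresh randomness. So (7) holds in all of the at most $N_1$ calls with probability at least $1-\delta$. Assume that it does.

Define the *gap* of $F_i$ on $[a,b]$ as
$$\tfrac12\big(F_i(a)+F_i(b)\big)-F_i\big(\tfrac{a+b}2\big).$$
The test in Algorithm 3 measures each gap to within $4\eta$. On a split interval, some gap therefore exceeds $2\eta$. On a retained interval, every gap is at most $10\eta$.

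*Number of temperatures.* An interval of width $h$ has gap at most $mh/2$, so no interval at depth $d$ is split. Consider the intervals $[kh,(k+1)h]$ at some smaller depth. For a fixed $i$, put
$$\Delta_l=F_i(lh/2)-F_i((l+1)h/2).$$
These numbers are nonnegative and nonincreasing, and their sum is at most $n$. The gap on the $k$th interval is $(\Delta_{2k}-\Delta_{2k+1})/2$. So the gaps with $k\ge p$ sum to at most
$$\frac{\Delta_{2p}}2\le\frac n{4p}.$$
At most $n/(8p\eta)$ of them exceed $2\eta$. Summing over $i\in I$, and allowing for the first $p$ intervals, the number of splits at this depth is at most
$$p+\frac{|I|n}{8p\eta}\le2p .$$
There are thus at most $2pd$ splits in all. At most $4pd+3=N_1$ temperatures are requested, and the algorithm does not abort.

*Accuracy.* On any interval, a convex function lies within twice its gap of its chord. So interpolation in $\beta$ recovers each $F_i$ to within $20\eta+2\eta$ on $[0,\beta_{\max}]$.

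Beyond $\beta_{\max}$, only configurations with $C(\sigma)\ge1$ change their contribution to (1). They contribute at most $\exp(-2\beta_{\max})=\eta\,\mathrm e^{-n}$, while $\zeta\ge2^{-n}$. Hence $F_i$ changes by at most $\eta$ there. Lemma 5 then bounds the total error by $23\eta$.

*Cost.* There are at most $N_1=\widetilde O(\sqrt{|I|n/\varepsilon})$ calls, each costing $\widetilde O(n^2/\varepsilon^2)$. In part 1, $|I|=1$. In part 2, $|I|=\widetilde O(\sqrt{n/\varepsilon})$. ∎

### C. Implementation

Let $b_v=\sum_{e\ni v}a_e(X)$. Let $b_{\rm odd}$ and $b_{\rm even}$ be the sums of $b_v$ over the odd and the even vertices. While $X$ is unchanged, the total rate at time $s$ is $\tau(b_{\rm odd}\mathrm e^s+b_{\rm even}\mathrm e^{-s})$.

To find the next flip after time $s$, draw an exponential variable $\xi$ of mean one and solve
$$\tau\big[b_{\rm odd}(\mathrm e^{s'}-\mathrm e^{s})+b_{\rm even}(\mathrm e^{-s}-\mathrm e^{-s'})\big]=\xi$$
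for $s'>s$. This is an equation of degree at most two in $\mathrm e^{s'}$. If it has no solution with $s'\le S$, there are no further flips.

Otherwise, choose the odd or the even vertices with odds $b_{\rm odd}\mathrm e^{s'}:b_{\rm even}\mathrm e^{-s'}$. Within that set, choose $v$ in proportion to $b_v$. Then choose $e\ni v$ in proportion to $a_e(X)$ and flip it. This realizes the rates of Algorithm 1 exactly.

We keep a binary tree of partial sums for each parity and for the edges at each vertex. A flip alters a constant number of leaves, so selection and updating take $O(\log n)$ operations. The integrand $K(X_t)$ is constant between flips.

In thinning, the classes are found by labelling the components of each $\Gamma_i$ and radix sorting the vertices by their $L$ labels.

### D. Comparison with stratified sampling

In zero field, level $i$ of the search tree of $\mathcal A_{\rm cycle}$ decides whether to add the $i$th cycle of a basis. At each level the algorithm keeps one weighted representative for each edge count. The basis and its order are left to the user, and [2] reports that minimum cycle bases work best in experiments. Such a basis does not ensure a polynomial variance.

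**Proposition 3.** *There are connected planar graphs of bounded degree, with ordered minimum cycle bases, such that the following holds for each fixed $\lambda\in(0,1)$. The zero-field estimate from $\mathcal A_{\rm cycle}$ needs $\mathrm e^{\Omega(n)}$ runs to reach $Z'/2$ with probability $1/2$. In particular, its relative variance is $\mathrm e^{\Omega(n)}$.*

*Proof.* A *diamond* is two triangles sharing an edge. Join $k$ diamonds and $k$ triangles into a chain by bridges, so that $n=7k$. The $3k$ triangles form a minimum cycle basis. List first one triangle from each of the $2k$ blocks, and then the remaining $k$.

A node at level $2k$ is a set $T$ of blocks, and it has $3|T|$ edges. By induction on the level, the stratum with $|T|=i$ has weight exactly $\binom{2k}i$, and its representative $T_i$ is uniform in it. Let $f(T)$ be the sum of $\lambda^{|X|}$ over the leaves $X$ below $T$. Chen's procedure is unbiased from any level onward [3]. So, given these representatives, the final estimate $\hat Z'$ has mean $\sum_i\binom{2k}if(T_i)$.

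Under the distribution $f(T)/Z'$, the blocks are chosen independently. Diamonds and triangles are chosen with respective probabilities
$$p_1=\frac{\lambda^3+\lambda^4}{1+2\lambda^3+\lambda^4},\qquad p_2=\frac{\lambda^3}{1+\lambda^3},$$
and $p_1>p_2$. Put $\alpha=(p_1-p_2)/2$. Call $T$ *skewed* if its diamonds outnumber its triangles by at least $\alpha k$.

Hoeffding's inequality, which also holds for sampling without replacement [20], gives two bounds. The sets that are not skewed contribute at most $\mathrm e^{-\alpha^2k}Z'$ to $Z'$. Each $T_i$ is skewed with probability at most $\mathrm e^{-\alpha^2k/4}$.

The first bound shows that
$$\mathbb E\big[\hat Z'\,\mathbf 1(\text{no }T_i\text{ is skewed})\big]\le\mathrm e^{-\alpha^2k}Z' .$$
By a union bound and Markov's inequality, the average of $N$ runs reaches $Z'/2$ with probability at most
$$N(2k+1)\mathrm e^{-\alpha^2k/4}+2\mathrm e^{-\alpha^2k}.$$
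This proves the first claim. The second follows from Chebyshev's inequality. ∎

The proposition concerns one admissible ordering. It does not settle the behavior of $\mathcal A_{\rm cycle}$ on grids.

## V. Physical Quantities

We now use the table to bound thermodynamic averages. The mean energy is $-\partial_\beta\ln Z$ at fixed $B$, and the mean magnetic moment is $\partial\ln Z/\partial(\beta B)$ at fixed $\beta$. In each case $\ln Z$ is convex in the variable concerned. Its second derivative is the variance of the corresponding observable.

**Corollary 4.** *Let $\phi(x)$ denote $\ln Z$ as a function of either variable, and let $\hat\phi$ be the estimate from part 2 of Theorem 2. With probability at least $1-\delta$, simultaneously for all parameters and all $h>0$ with $[x-h,x+h]$ in the domain,*
$$\frac{\hat\phi(x)-\hat\phi(x-h)-2\varepsilon}h\le\phi'(x)\le\frac{\hat\phi(x+h)-\hat\phi(x)+2\varepsilon}h .$$
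*If the variance is at most $v$ on $[x-h,x+h]$, the two bounds differ by at most $hv+8\varepsilon/h$.*

*Proof.* By convexity, $\phi'(x)$ lies between the backward and forward difference quotients of $\phi$. These differ by at most $hv$. Replacing $\phi$ by $\hat\phi$ changes each by at most $2\varepsilon/h$. ∎

For $h=\sqrt{8\varepsilon/v}$, the enclosure has width at most $4\sqrt{2\varepsilon v}$. This is of order $\sqrt\varepsilon$ times the scale of the thermal fluctuations.

## VI. Conclusions

The partition function of any ferromagnetic Ising model with a consistent field can be estimated in $\widetilde O(n^2/\varepsilon^2)$ operations. For equal bond strengths and fixed accuracy, a table valid at all temperatures and all fields can be computed in subcubic time. This achieves the simultaneous estimate sought in [2], with a proven error bound and a smaller exponent.

Our guarantees concern $Z$ and the enclosures of Section V. They do not give relative errors for individual coefficients $x_{k,e}$, for the specific heat, or for the susceptibility. We have not optimized the constants, and we make no claim about speed in practice.

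The calls at different temperatures are independent in our algorithm. It remains open whether sharing work among them can bring the cost of the entire table down to $\widetilde O(n^2)$ at fixed accuracy.
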